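\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rque}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ic}{\mathcal I}
\newcommand{\bp}{\bar\phi}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\title[From two species to Maxwell-Boltzmann and KdV]{From the collisionless two-species Vlasov-Poisson system to the Maxwell-Boltzmann law and Korteweg-de Vries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the limit of small electron mass in the two-species Vlasov-Poisson system, without collisions. In $\R^3$ we derive the Vlasov-Poisson system for ions with the Maxwell-Boltzmann law, for an open set of repulsive potentials of arbitrary amplitude. For small potentials of any shape we find the exact order of the error. For flat-topped electron distributions we justify the limit for all non-trapping potentials and, in one dimension, derive the Korteweg-de Vries equation. The proofs combine a relative entropy with correctors built on the electron trajectories.
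\end{abstract}

\section{The massless electron scaling of the Vlasov-Poisson system}

\subsection{The two-species system and the model for ions}

We consider a collisionless plasma of ions and electrons, with mass ratio $m_e/m_i=\delta^2$. We measure time on the scale of the ions and multiply the electron velocities by $\delta$. The two distribution functions and the electric potential then solve
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\pa_t f_i+v\cdot\na_x f_i-\na\phi\cdot\na_v f_i=0,\\
&\delta\,\pa_t f_e+v\cdot\na_x f_e+\na\phi\cdot\na_v f_e=0,\\
&-\Delta\phi=\rho_i-\rho_e,\qquad \rho_{i,e}=\int f_{i,e}\,dv .
\end{aligned}\right.
\end{equation}
Since $\delta$ is small, one usually eliminates the electrons by assuming that $f_e=F(|v|^2/2-\phi)$ for a fixed profile $F$. This gives the system for ions
\begin{equation}\label{ION}
\left\{\begin{aligned}
&\pa_t\bar f+v\cdot\na_x\bar f-\na\bp\cdot\na_v\bar f=0,\\
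&-\Delta\bp+N(\bp)=\bar\rho:=\int\bar f\,dv,\qquad N(\phi):=\int F\big(\tfrac{|v|^2}2-\phi\big)\,dv .
\end{aligned}\right.
\end{equation}
For a Maxwellian profile, $N(\phi)=e^\phi$ is the \emph{Maxwell-Boltzmann law}. This model has been much studied, see \cite{Bou,HK11} and the survey \cite{GPI}. It is the starting point of Han-Kwan's derivation of the Korteweg-de Vries (KdV) and Zakharov-Kuznetsov equations \cite{HK13}, where the law for the electrons is a postulate. We ask whether \eqref{ION}, and then KdV, follow from \eqref{VP}.

\subsection{The massless limit}

The derivations of \eqref{ION} and of its variants that we know of use a collision operator, or start from a fluid model:
\begin{itemize}
\item \emph{Collisions between electrons}, assuming the existence of regular enough solutions: Bardos, Golse, Nguyen and Sentis \cite{BGNS};
\item \emph{Fokker-Planck collisions}, with a magnetic field: Herda \cite{He};
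\item \emph{Landau collisions}: Flynn and Guo \cite{FG};
\item \emph{Two-fluid Euler-Poisson}: Grenier, Guo, Pausader and Suzuki \cite{GGPS}.
\end{itemize}
Similarly, KdV has been obtained from fluid models \cite{GP,LLS,KW}, and from kinetic equations for ions in which the electron density is a prescribed function of the potential \cite{HK13,DYY}.

Without collisions no dissipation selects the profile of $f_e$. Moreover the electron equation has to be followed, in a nonlinear regime, for a time $1/\delta$ on its own scale. Physicists have long known that electrons trapped in a potential well need not obey the Maxwell-Boltzmann law (Gurevich \cite{Gu}), and that they change the nonlinearity in KdV (Schamel \cite{Sch}). See also the numerical experiments in \cite{BH}.

We use another selection mechanism. In an infinite plasma, an electron that is not trapped comes from far away, and it carries the distribution of the background. We prove the following results, for all weak solutions of \eqref{VP} with well-prepared data.
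\begin{itemize}
\item For Maxwellian electrons in $\R^3$, solutions of \eqref{VP} converge to those of \eqref{ION}, at rate $\sqrt\delta$, as long as $\bp$ stays in an open set of repulsive potentials. This set contains potentials of arbitrary amplitude (Theorem \ref{main}(i)).
\item For Maxwellian electrons and a potential of any shape and of size $\eps$, the error as $\delta\to0$ is $O(\eps^{7/4})$, and this is optimal. In the sense of distributions, the Maxwell-Boltzmann law holds up to $O(\eps^{5/2})$, hence including its quadratic term (Theorem \ref{small}).
\item If $F$ is constant at low energy, convergence holds for every potential that traps no electron of higher energy, in particular for all small data (Theorem \ref{main}(ii)). In one dimension, such electrons and cold ions lead directly to KdV (Theorem \ref{KdV}).
\end{itemize}

\begin{center}
\begin{tikzpicture}
\node[draw,inner sep=7pt] (a) at (0,0) {Two-species Vlasov-Poisson};
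\node[draw,inner sep=7pt] (b) at (7.6,0) {Vlasov-Poisson for ions};
\node[draw,inner sep=7pt] (c) at (7.6,-2.2) {KdV};
\draw[->] (a) -- node[above]{Section \ref{sec2}} (b);
\draw[->] (a) -- node[below left]{Section \ref{sec3}} (c);
\draw[->] (b) -- node[right]{\cite{HK13}} (c);
\end{tikzpicture}
\end{center}

Some hypothesis on the shape of the potential is necessary in the first result (Remark \ref{sharp}). Ours is only sufficient, and we do not identify the exact limit for Maxwellian electrons in the presence of wells.

The proofs use the relative entropy method \cite{Yau,Br,HK11,HK13}, applied to an energy-Casimir functional (see \cite{Re}). In the derivative of this functional one term is linear in the perturbation: it is the work done on the electrons by the slow variation of the potential. We remove it with a corrector, in the spirit of adiabatic theorems \cite{Ka} and of perturbed test functions \cite{Ev}. The main point is to bound the velocity gradient of the corrector in $L^\infty_xL^2_v$, uniformly in $\delta$. Three families of electrons threaten this bound: the slow ones, those that linger at the top of the potential barrier, and the thin beams that link distant points to the perturbation. The last two are controlled because the dimension is three.

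\subsection{Organization of the paper}
Section \ref{sec2} treats the massless limit in $\R^3$. Section \ref{sec3} treats the combined massless, cold ions and long wave limit on the circle, which requires a second corrector. Two appendices contain the Cauchy theory for \eqref{VP} and \eqref{ION}.

Throughout, $\jp x=(1+|x|^2)^{1/2}$, and $\vartheta$ is a smooth non-increasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The constants hidden in $\lesssim$ and $O(\cdot)$ never depend on $\delta$ in Sections \ref{sec2} and \ref{sec3}.

\section{From the two-species system to the Vlasov-Poisson system for ions}\label{sec2}

In this section $x,v\in\R^3$.

\subsection{Preliminaries}

At infinity both densities equal $1$, and $f_i=\mu(v):=G(|v|^2/2)$, $f_e=F(|v|^2/2)$. The ion profile $G\in C^\infty(\R)$ is unbounded, strictly decreasing on $(-\infty,h_1]$ and zero on $[h_1,\infty)$, with $h_1>0$. The electron profile is of one of two kinds:
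\begin{itemize}
\item \emph{Maxwellian}: $F(h)=(2\pi)^{-3/2}e^{-h}$;
\item \emph{flat-topped}: $F\in C^\infty(\R)$ is constant on $(-\infty,h_0]$ with $h_0>0$, strictly decreasing on $[h_0,\infty)$, and equal to $ce^{-\beta h}$ for large $h$, with $c,\beta>0$.
\end{itemize}
In both cases $N$ maps $\R$ onto $(0,\infty)$, $N'>0$ and $N(0)=1$. For $P=F$ or $G$, let $P^{-1}$ be the inverse of $P$ on $(0,\sup P)$, and set
\[
\eta_P(f,h):=\int_{P(h)}^f\big(h-P^{-1}(s)\big)\,ds,
\]
with $\eta_P=+\infty$ if $f>\sup P$. This function is non-negative and convex in $f$. It has the form
\begin{equation}\label{form}
\eta_P(f,h)=C_P(f)+hf-W_P(h),\qquad C_P\text{ continuous},\quad W_P'=P .
\end{equation}
In the Maxwellian case $\eta_F=f\log(f/F(h))-f+F(h)$.

\begin{lem}\label{coer}
Let $h\ge-A$, $0\le f\le A$, $u=f-P(h)$ and $\eta=\eta_P(f,h)$. There is $\gamma>0$ such that, for any fixed large $H$,
\begin{equation}\label{coer1}
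u^2\lesssim\eta,\qquad |u|\lesssim e^{-\gamma h}\sqrt\eta+\one_{h\ge H}\,\eta/h .
\end{equation}
If $P=F$ is flat-topped and $h\le h_0$, then $\eta\ge(h_0-h)|u|$.
\end{lem}

\begin{proof}
$P$ is Lipschitz on half-lines $[-A',\infty)$, so $|h-P^{-1}(s)|\gtrsim|s-P(h)|$. This gives the first bound, and the second one for $h\le H$. Let $h\ge H$. If $P=G$, then $\eta\ge(h-h_1)f$. If $P=F$ and $f\le F(h/2)$, then $\beta\eta=f\log(f/F(h))-u\ge u^2/(2F(h/2))$, where $\beta=1$ for the Maxwellian. If $f\ge F(h/2)$, convexity gives $\eta/u\ge h/2-1/\beta$. So $\gamma=\beta/4$ works. The last claim follows from $F^{-1}\ge h_0$.
\end{proof}

If $h-|v|^2/2$ is bounded and $S=\int\eta\,dv$, then \eqref{coer1} and the bound on $u$ give
\begin{equation}\label{mom}
\int|u|\,dv\lesssim S^{1/2}+S^{3/5},\qquad\int\jp v^2|u|\,dv\lesssim S^{1/2}+S .
\end{equation}

The energy of \eqref{VP}, relative to the background, is
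\[
\Ec(t):=\iint\eta_G\big(f_i,\tfrac{|v|^2}2\big)+\iint\eta_F\big(f_e,\tfrac{|v|^2}2\big)+\frac12\int|\na\phi|^2,
\]
where $\phi\in\dot H^1\subset L^6$. The next two theorems are proved in the appendices.

\begin{thm}\label{weak}
For $\delta>0$ and bounded non-negative data with $\Ec(0)<\infty$, system \eqref{VP} has a global solution in the sense of distributions, weakly-$*$ continuous in time, such that for all $t\ge0$
\[
0\le f_{i,e}(t)\le\|f_{i,e}(0)\|_\infty,\qquad\Ec(t)\le\Ec(0).
\]
\end{thm}

Any solution with these properties is called a \emph{weak solution}. By \eqref{mom}, $\na\phi\in L^\infty_tW^{1,5/3}_{loc}$. The theory of DiPerna and Lions \cite{DL} for bounded solutions of transport equations with divergence-free Sobolev fields therefore applies: $f_i$ and $f_e$ are continuous in time with values in $L^1_{loc}$, and any continuous function of $f_i$ (or $f_e$) solves the same transport equation.

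We fix $\alpha>3$, and let $\mathcal S$ be the space of smooth functions for which all the norms
\[
\|\phi\|_k:=\sum_{j\le k}\sup_x\,\jp x^{\alpha+j}|\na^j\phi(x)|
\]
are finite. A \emph{regular solution} of \eqref{ION} on $[0,T]$ is a smooth solution such that $\bar f\ge0$ vanishes for $|v|\ge R_0$, for some $R_0\ge2\sqrt{h_1}$, and all the derivatives in $(t,v)$ of $\bar f-\mu$ and $\bp$ are bounded in $\mathcal S$.

\begin{thm}\label{regular}
Let $\bar f_0\ge0$ have bounded support in $v$, with $\inf_x\int\bar f_0\,dv>0$ and all $\na_v^j(\bar f_0-\mu)$ bounded in $\mathcal S$. Then \eqref{ION} has a regular solution on some interval $[0,T]$. If these bounds are $O(\eps)$ with $\eps\to0$, for a fixed support, then any $T$ is allowed for small $\eps$, and the bounds on $\bar f-\mu$, $\bp$ and their derivatives are $O(\eps)$.
\end{thm}

\subsection{Formal derivation}

Given a regular solution, we write
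\[
h:=\frac{|v|^2}2-\bp,\qquad\psi:=\pa_t\bp,\qquad\Lc:=v\cdot\na_x+\na\bp\cdot\na_v .
\]
The characteristics of $\Lc$ are the trajectories $X(s)=X(s;t,x,v)$ of an electron in the frozen potential:
\begin{equation}\label{traj}
\ddot X=\na\bp(t,X),\qquad(X,\dot X)(0)=(x,v).
\end{equation}
They preserve $h$. Let us insert $f_e=f_0+\delta f_1+\dots$ in \eqref{VP}, taking $\phi=\bp$ for simplicity:
\begin{align*}
&O(1):\quad\Lc f_0=0,\\
&O(\delta):\quad\Lc f_1=-\pa_tf_0 .
\end{align*}
On a trajectory that comes from infinity, the first equation gives $f_0=F(h)$. The second one then reads $\Lc f_1=\psi F'(h)$. It can be integrated along unbounded trajectories. On a periodic orbit it would force the average of $\psi$ to vanish, unless $F'(h)=0$. This suggests that only the trapped electrons with $F'(h)\ne0$ can obstruct the limit.

\subsection{Rigorous derivation}

Let $\eps>0$ satisfy $\sup_t\|\pa_t^j\bp(t)\|_2\le\eps$ for $j=0,1,2$. It need not be small. With $K=\max(1,\eps)$, set
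\[
\zeta(t,v):=\tfrac12|v|^2\big(1-\vartheta(|v|-R_0-Kt)\big).
\]
The relative entropy is
\begin{equation}\label{H}
\Hc(t):=\iint\Big(\frac12(f_i-\bar f)^2+\zeta f_i\Big)+\iint\eta_F(f_e,h)+\frac12\int|\na\phi-\na\bp|^2 .
\end{equation}
It vanishes at $t=0$ for the data $f_i=\bar f$, $f_e=F(h)$, which have finite energy.

\begin{thm}\label{main}
There is an open subset $\mathcal R$ of $\mathcal S$, containing every radial $\phi_*\in\mathcal S$ such that
\begin{equation}\label{rep}
\inf_{r>0}\ \jp r^{\alpha+2}\,\phi_*'(r)/r>0,
\end{equation}
with the following property. Let $(\bar f,\bp)$ be a regular solution of \eqref{ION} on $[0,T]$. Assume one of the following.
\begin{itemize}
\item[(i)] $F$ is Maxwellian and $\bp(t)\in\mathcal R$ for all $t\in[0,T]$.
\item[(ii)] $F$ is flat-topped and there is $h_*\in(0,h_0)$ such that, for all $t\in[0,T]$, no trajectory \eqref{traj} with $h\ge h_*$ stays bounded as $s\to+\infty$.
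\end{itemize}
Then for every $A$ there are $C,\delta_0>0$ such that, for $\delta\le\delta_0$, every weak solution of \eqref{VP} with data bounded by $A$ satisfies
\[
\forall t\in[0,T],\qquad\Hc(t)\le C\big(\Hc(0)+\delta\big).
\]
\end{thm}

From \eqref{coer1} and \eqref{mom} we get:

\begin{coro}
If in addition $\Hc(0)\lesssim\delta$, then, uniformly on $[0,T]$,
\[
\|f_i-\bar f\|_{L^2}+\|f_e-F(h)\|_{L^2}+\|\na\phi-\na\bp\|_{L^2}+\|\rho_e-N(\bp)\|_{L^2+L^{5/3}}\lesssim\sqrt\delta .
\]
In case (i), the electron density thus converges to $e^{\bp}$.
\end{coro}

\begin{rque}
Hypothesis (i) is open, so it holds on some time interval as soon as $\bp(0)\in\mathcal R$. For example, take $\bp(0)=-M\jp{x/\ell}^{-\alpha}$ with any $M>0$, and $\ell$ so large that $\bar\rho_0:=e^{\bp(0)}-\Delta\bp(0)$ has a positive lower bound. Then take $\bar f_0=\bar\rho_0(x)\mu(v-U(x))$ with any $U\in\mathcal S^3$. No symmetry is required of $\bar f$, nor of the solution of \eqref{VP}. Hypothesis (ii) holds whenever $2\eps<h_0$, by \eqref{vir} below.
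\end{rque}

The second theorem has no assumption on the shape of the potential.

\begin{thm}\label{small}
Let $F$ be Maxwellian and let $(\bar f,\bp)$ be a regular solution on $[0,T]$ with $\eps\le1$. There are $C,\delta_0>0$, depending only on $\alpha,G,A,T,R_0$ and a bound for $\|\na_v\bar f\|_\infty$, such that for $\delta\le\delta_0$ every weak solution with data bounded by $A$ satisfies
\begin{equation}\label{small1}
\forall t\in[0,T],\qquad\Hc(t)\le C\big(\Hc(0)+\eps^2\delta+\eps^{7/2}\big).
\end{equation}
If moreover $\delta\le\eps^{3/2}$ and $\Hc(0)\le\eps^{7/2}$, then for all $\Psi\in C_c^\infty((0,T)\times\R^3)$,
\begin{equation}\label{small2}
\Big|\int_0^T\!\!\int\Psi\Big(\rho_e-1-\phi-\frac{\phi^2}2\Big)\Big|\le C_\Psi\,\eps^{5/2}.
\end{equation}
\end{thm}

\begin{rque}\label{sharp}
The exponent $7/2$ is optimal. Take $\bar f_0=\mu(v-\eps U(x))$, with $U\in C_c^\infty$ and $\operatorname{div}U\not\equiv0$, and data with $\Hc(0)=0$. Then $\bp(0)=0$, and $\psi(0)=-\eps(1-\Delta)^{-1}\operatorname{div}U$ is non-zero with zero integral. By Theorem \ref{regular}, $\bp\ge c\eps$ on a fixed ball at a fixed small time. On this ball $F(h)\ge F(0)(1+c\eps/2)$ for $|v|^2\le c\eps$, whereas $f_e\le F(0)$. Hence $\Hc\gtrsim\eps^{7/2}$ at that time, for every $\delta$.
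\end{rque}

\subsection{Proof of Theorems \ref{main} and \ref{small}: the relative entropy inequality}

We set
\[
w:=f_i-\bar f,\qquad u:=f_e-F(h),\qquad n:=\int u\,dv,\qquad\chi:=\phi-\bp .
\]
Then $-\Delta\chi=\rho_i-\bar\rho-n$, and the $L^2$ norms of $w$, $u$, $\na\chi$ and the $L^6$ norm of $\chi$ are $O(\sqrt\Hc)$.

Let $Q(\phi)=\int_0^\phi(N-1)$. By \eqref{form},
\begin{equation}\label{shift}
\iint\eta_F(f_e,h)=\iint\eta_F\big(f_e,\tfrac{|v|^2}2\big)-\int\bp\,(\rho_e-1)+\int Q(\bp).
\end{equation}
Since $\int\na\phi\cdot\na\bp=\int\bp(\rho_i-\rho_e)$, the electrons drop out of $\Hc-\Ec$. More precisely $\Hc=\Ec+I_1+I_2+I_3$, with
\begin{gather*}
I_1=\iint B,\qquad B:=\tfrac12w^2+\zeta f_i-\eta_G\big(f_i,\tfrac{|v|^2}2\big),\\
I_2=-\int\bp\,(\rho_i-1),\qquad I_3=\int\Big(\frac12|\na\bp|^2+Q(\bp)\Big).
\end{gather*}

\medskip\noindent{\bf Study of $I_1$.}
The function $B$ is a sum of products of smooth functions of $(t,x,v)$ and of continuous functions of $f_i$. Using \eqref{ION}, \eqref{form} and $\mu\na_v\zeta=0$, we find
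\[
(\pa_t+v\cdot\na_x-\na\phi\cdot\na_v)B=w\,\na\chi\cdot\na_v\bar f+\pa_t\zeta\,f_i+\na\phi\cdot(v-\na_v\zeta)(f_i-\mu).
\]
The right-hand side has bounded support in $v$ and is integrable. We test with $\vartheta(|x|/R')\vartheta(|v|/R)$. We have $|B|\lesssim\eta_G+(\bar f-\mu)^2$, and $|B|\lesssim f_i$ for large $|v|$. So $\jp vB$ is integrable and we may let $R'\to\infty$. The error due to the velocity cutoff is at most
\[
\frac CR\|\na\phi\|_{L^2}\Big\|\int_{R\le|v|\le2R}f_i\,dv\Big\|_{L^2}\lesssim R^{-1/2}\Ec,
\]
because the square of the inner integral is $\lesssim R^3\cdot R^{-2}\int\eta_G\,dv$. Therefore $I_1'$ is the integral of the right-hand side above.

\medskip\noindent{\bf Study of $I_2$ and $I_3$.}
The same cutoffs justify the continuity equation for the ions. Together with the Poisson equation in \eqref{ION}, it gives
\[
I_2'+I_3'=-\iint\na\bp\cdot v\,(f_i-\mu)-\int\psi\,(\rho_i-\bar\rho).
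\]

\medskip\noindent{\bf Study of the sum.}
We add these identities and write $f_i-\mu=w+(\bar f-\mu)$, noting that $\zeta=0$ near the support of $\bar f-\mu$:
\begin{align*}
(I_1+I_2+I_3)'={}&\iint w\,\na\chi\cdot(v-\na_v\zeta+\na_v\bar f)+\iint(\pa_t\zeta-\na\bp\cdot\na_v\zeta)f_i\\
&+\iint\na\chi\cdot v\,(\bar f-\mu)-\int\psi\,(\rho_i-\bar\rho).
\end{align*}
The first term is $O(\Hc)$, since $v-\na_v\zeta+\na_v\bar f$ is bounded and has bounded support in $v$. The second is at most $C\Hc$, since $|\na\bp|\le K$ implies $\pa_t\zeta-\na\bp\cdot\na_v\zeta\le C\zeta$. The third equals
\[
\int\chi\,\pa_t\bar\rho=\int\chi\,\big(N'(\bp)\psi-\Delta\psi\big)=\int\psi\,\big(N'(\bp)\chi+\rho_i-\bar\rho-n\big).
\]
As $N'(\bp)=-\int F'(h)\,dv$ and $\Ec(t)\le\Ec(0)$, we obtain
\begin{equation}\label{key}
\Hc(t)\le\Hc(0)+C\int_0^t\Hc-\int_0^t\!\!\iint\psi\,\big(u+\chi F'(h)\big).
\end{equation}
The last term is linear in the perturbation. To control it we need to understand the trajectories \eqref{traj}.

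\subsection{Proof of Theorems \ref{main} and \ref{small}: the electron trajectories}

Let $\mathcal J\subset(0,\infty)$ be an interval. We say that the electrons with energy in $\mathcal J$ \emph{escape} if there are constants $C,\Lambda,k_0>0$ and $m>2\Lambda$ with the following property. To each $(t,x,v)$ with $h\in\mathcal J$ one can attach a length $b\ge1$ and a time interval $\Ic\subset[0,\infty)$, with left endpoint $s_1$ and length $D\in[0,\infty]$, so that:
\begin{itemize}
\item[(E1)] $|X(s_1)|\le Cb$, and $b+\sqrt h\operatorname{dist}(s,\Ic)\le C\jp{X(s)}$ for all $s\ge0$;
\item[(E2)] $\eps b^{-\alpha}\le Ch$;
\item[(E3)] if $D>0$, then $b=1$, $C^{-1}\le h\le C$, and $|\na^2\bp(X(s))|\le\Lambda^2$ on $\Ic$;
\item[(E4)] for all $(t,x)$ and $k\ge k_0$, $|\{v:D\ge k\}|\le Ce^{-mk}\jp x^{-2}$.
\end{itemize}
One should think of $b$ as the distance of closest approach to the origin, and of $D$ as a delay. In (E3) we use the operator norm.

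\begin{lem}\label{geom}
For a suitable choice of $\mathcal R$, the electrons with energy in $\mathcal J$ escape in the following cases:
\begin{itemize}
\item[(a)] $\mathcal J=[2\eps,\infty)$, with $D=0$ and absolute constants;
\item[(b)] $\mathcal J=[h_*,\infty)$, under hypothesis (ii);
\item[(c)] $\mathcal J=(0,\infty)$, under hypothesis (i). In this case $h>0$ everywhere.
\end{itemize}
\end{lem}

\begin{proof}
We start from the virial identity
\begin{equation}\label{vir}
\frac{d^2}{ds^2}\frac{|X|^2}2=|\dot X|^2+X\cdot\na\bp=2h+2\bp+X\cdot\na\bp .
\end{equation}
If this is $\gtrsim h$ along the whole trajectory, we let $s_1$ minimize $|X|$ on $[0,\infty)$, and take $D=0$, $b=\jp{X(s_1)}$. Then (E1) follows by convexity. Suppose instead that it is $\gtrsim h$ outside a fixed closed ball $\mathcal B$ centered at $0$, which the trajectory meets. Once the trajectory has left $\mathcal B$, it cannot come back. We take $\Ic=\{s\ge0:X(s)\in\mathcal B\}$ and $b=1$, and (E1) follows in the same way.

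(a) Here \eqref{vir} is at least $2h-2\eps\ge h$, and (E2) is clear.

(b) By (a) we may assume $h_*\le h\le2\eps$. Choose $\mathcal B$ so large that $|2\bp+x\cdot\na\bp|\le h_*$ outside it. Every trajectory starting in $\mathcal B$ leaves it, so $D$ is bounded, by compactness of the set of the $(t,x,v)$ concerned. This gives (E1)--(E4), with $\Lambda^2=\eps$.

(c) Fix $\phi_*$ satisfying \eqref{rep}, and write $\na^2\phi_*(0)=\lambda^2\mathrm{Id}$ with $\lambda>0$. We prove the property, with uniform constants, for the potentials $\phi$ with $\|\phi-\phi_*\|_4<\theta$, where $\theta$ is small depending on $\phi_*$. We then define $\mathcal R$ as the union of these balls. The compact path $\bp([0,T])$ is covered by finitely many of them. (Each time $t$ may use the constants $\Lambda,m$ of its own ball. All the estimates below are at fixed $t$.)

Such a $\phi$ has a critical point at distance $O(\theta)$ from $0$. After a translation we may assume $\na\phi(0)=0$ and $\|\phi-\phi_*\|_3\lesssim\theta$. Then $|\na(\phi-\phi_*)|\lesssim\theta|x|\jp x^{-\alpha-2}$, so that
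\[
x\cdot\na\phi\gtrsim|x|^2\jp x^{-\alpha-2},\qquad-\phi\gtrsim\jp x^{-\alpha}.
\]
Thus \eqref{vir} is $\gtrsim h$ outside the ball $\mathcal B$ of any fixed radius $r_0$. Moreover $h\ge-\phi(X(s_1))\gtrsim b^{-\alpha}$. By (a) we may assume $h\le2\eps$. We obtain (E1)--(E3) with $\Lambda=1.1\lambda$, if $r_0$ and $\theta$ are small. It remains to prove (E4), with $m=2.7\lambda$.

We use the stable manifold theorem, with $C^1$ dependence on the vector field \cite{HPS}. If $r_0$ and then $\theta$ are small, the local stable manifold of the hyperbolic point $(0,0)$ is, over $\mathcal B$, a graph $v=-\Sigma(x)$. As $\theta\to0$, $\Sigma$ converges in $C^1(\mathcal B)$ to the radial field $\Sigma_*=\sqrt{2(\phi_*-\phi_*(0))}\,x/|x|$, which satisfies $\na\Sigma_*(0)=\lambda\,\mathrm{Id}$. We may thus assume that the symmetric part of $\na\Sigma$ is at least $0.9\lambda$. Invariance of the graph and conservation of energy give
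\[
(\Sigma\cdot\na)\Sigma=\na\phi,\qquad\tfrac12|\Sigma|^2=\phi-\phi(0).
\]
Hence $Y=\dot X+\Sigma(X)$ solves $\dot Y=(Y\cdot\na)\Sigma$ on $\Ic$, where it is bounded. If $D\ge k$, we deduce that
\begin{equation}\label{entry}
|\dot X(s_1)+\Sigma(X(s_1))|+|h+\phi(0)|\lesssim p_k:=e^{-0.9\lambda k}.
\end{equation}
If $x\in\mathcal B$, then $s_1=0$, so $v$ lies in a ball of radius $Cp_k$, and (E4) holds.

Let $|x|>r_0$. Write $X=r\omega$ with $|\omega|=1$, and $L=X\wedge\dot X$. By \eqref{entry},
\begin{equation}\label{entry2}
L=-r_0\,\omega\wedge\Sigma(r_0\omega)+O(p_k)\qquad\text{at }s=s_1 .
\end{equation}
The function of $\omega$ on the right tends to $0$ in $C^1$ as $\theta\to0$, since $\Sigma_*$ is radial. Also $\dot L=X\wedge\na(\phi-\phi_*)$, whose integral over $[0,s_1]$ is $O(\theta)$ by (E1). So $L$ is small on $[0,s_1]$ if $\theta$ is small and $k\ge k_0$. Since $\phi-\phi(0)\gtrsim1$ outside $\mathcal B$, we get on this interval
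\[
\dot r=-\big(2h+2\phi(r\omega)-|L|^2/r^2\big)^{1/2}\le-c<0 .
\]
We may therefore use $r\in[r_0,|x|]$ as the variable:
\[
\frac{d\omega}{dr}=\frac{L\wedge\omega}{r^2\,\dot r},\qquad\frac{dL}{dr}=\frac{r\omega\wedge\na(\phi-\phi_*)(r\omega)}{\dot r}.
\]
The right-hand sides are Lipschitz in $(\omega,L,h)$, with constants $O(r^{-2})$ and $O(\theta r^{-\alpha})$, which are integrable in $r$.

Consider two trajectories starting from $x$, both with $D\ge k$, and denote differences by $[\,\cdot\,]$. Let $L_0=x\wedge v$. By \eqref{entry}, $|[h]|\lesssim p_k$. Gronwall's lemma gives, at $r=r_0$,
\[
|[\omega]|\lesssim|[L_0]|+p_k,\qquad|[L]-[L_0]|\lesssim\theta\,(|[L_0]|+p_k).
\]
By \eqref{entry2}, $|[L]|\le o(1)|[\omega]|+Cp_k$ there, where $o(1)\to0$ with $\theta$. Hence $|[L_0]|\lesssim p_k$. So the component of $v$ orthogonal to $x$ lies in a disc of radius $Cp_k/|x|$. By the formula for $\dot r$, the radial component lies in an interval of length $Cp_k$. This is (E4).
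\end{proof}

We now assume that the electrons with energy in $\mathcal J$ escape. By (E4), $D<\infty$ for almost every $v$. We define
\[
\Gamma:=(1+D)\,e^{\Lambda D}\,b^{1-\alpha}h^{-1/2}\ \text{ if }h\in\mathcal J,\qquad\Gamma:=0\ \text{ otherwise}.
\]
Below, the constants depend on $\eps$ only through an upper bound and through the constants in (E1)--(E4).

\begin{lem}\label{flow}
Let $\Psi(t,x)$ be smooth, with $\|\Psi\|_1+\|\pa_t\Psi\|_0\le1$. If $h\in\mathcal J$ and $D<\infty$, then
\begin{equation}\label{flow1}
\int_0^\infty\!\big(|\Psi(t,X)|+|\pa_t[\Psi(t,X)]|\big)ds\lesssim\Gamma,\qquad\int_0^\infty\!|\na_v[\Psi(t,X)]|\,ds\lesssim\frac{\jp x\,\Gamma}{b\sqrt h}.
\end{equation}
Moreover $\jp v\Gamma\lesssim1$ for large $h$, and for all $(t,x)$,
\begin{equation}\label{flow2}
\int\frac{\jp x^2\,\Gamma^2}{b^2h}\,dv\lesssim\eps^{-1/2},\qquad\int\jp v^2(\Gamma+\Gamma^2)\,e^{-\gamma h}\,dv\lesssim\jp x^{-2}.
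\end{equation}
\end{lem}

\begin{proof}
Let $\tau=b/\sqrt h$ and $d(s)=1+\operatorname{dist}(s,\Ic)/\tau$. By (E1) and (E2), $\jp X\gtrsim bd$ and
\begin{equation}\label{along}
|\na^j\bp(X)|+|\na^j\psi(X)|\lesssim h\,b^{-j}d^{-\alpha-j},\qquad j\le2 .
\end{equation}
In particular $|\dot X|\lesssim\sqrt h$. Taking $s=0$ in (E1) gives $b+\sqrt h\,s_1\lesssim\jp x$. The derivative of $X\wedge\dot X$ is $O(hd^{-\alpha})$. Integrating it over $[0,s_1]$, we find
\begin{equation}\label{ang}
|x\wedge v|\lesssim b\sqrt h .
\end{equation}

Both $J=\na_vX$ and $J=\pa_tX$ solve $\ddot J=\na^2\bp(X)J+g$, with $g=0$ and $g=\na\psi(X)$ respectively. Outside $\Ic$, let $s_*$ be the nearest endpoint of $\Ic$, and set
\[
M=\tau|\dot J|+|J-(s-s_*)\dot J| .
\]
Then $|J|\le dM$ and $\dot M\le\tau d\,|\ddot J|$. By \eqref{along}, $\dot M\lesssim\tau^{-1}d^{-\alpha}M$ in the first case, and $\dot M\lesssim\tau^{-1}d^{-\alpha}(M+b)$ in the second. The integral of $\tau^{-1}d^{-\alpha}$ outside $\Ic$ is bounded. If $D>0$, then $\tau$ is comparable to $1$, and on $\Ic$ the quantity $Z=\Lambda|J|+|\dot J|$ satisfies $\dot Z\le\Lambda Z+|g|$. Initially $M\lesssim\tau+s_1\lesssim\jp x/\sqrt h$ in the first case, and $M=0$ in the second. Hence
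\[
|\na_vX|\lesssim e^{\Lambda D}d\,\jp x/\sqrt h,\qquad|\pa_tX|\lesssim e^{\Lambda D}d\,b .
\]
Since $|\Psi|+|\pa_t\Psi|\lesssim(bd)^{-\alpha}$ and $|\na\Psi|\lesssim(bd)^{-\alpha-1}$ along $X$, \eqref{flow1} follows. For large $h$ we have $D=0$, so $\jp v\Gamma\lesssim1$.

We turn to \eqref{flow2}. Where $D>0$, $b=1$ and $h$ is comparable to $1$. By \eqref{ang} this set of velocities has measure $O(\jp x^{-2})$. By (E4) and $m>2\Lambda$, the integral of $(1+D)^2e^{2\Lambda D}$ over it is also $O(\jp x^{-2})$, which is enough.

Where $D=0$, we decompose into shells $\sigma^2\le h<4\sigma^2$, $\sigma\in2^{\mathbb Z}$. On a shell, $|v|\lesssim\sigma$. By (E2) and \eqref{ang},
\[
b\gtrsim b_\sigma+|x\wedge v|/\sigma,\qquad b_\sigma:=\max\big(1,(\eps/\sigma^2)^{1/\alpha}\big).
\]
Integrating first in the two directions orthogonal to $x$, we get for $p>2$
\[
\int_{\text{shell}}b^{-p}\,dv\lesssim\sigma^3\,b_\sigma^{2-p}\jp x^{-2}.
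\]
With $p=2\alpha$, the first integral in \eqref{flow2} is bounded by $\sum_\sigma\sigma^{-1}b_\sigma^{2-2\alpha}$. This is $O(\eps^{-1/2})$, because $4-4/\alpha>1$. With $p=\alpha-1$ and $p=2\alpha-2$, the second is bounded by $\jp x^{-2}\sum_\sigma(\sigma^2+\sigma)\jp\sigma^2e^{-\gamma\sigma^2}$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{small}: the corrector}

Let $a(t,x,v)$ be smooth and compactly supported. We use it as a test function in the equation for $f_e$, and subtract the corresponding identity for $F(h)$, which solves $(\delta\pa_t+\Lc)F(h)=-\delta\psi F'(h)$. Two integrations by parts give
\[
\iint F(h)\,\na\chi\cdot\na_va=-\iint aF'(h)\,v\cdot\na\chi=\iint\chi F'(h)\,\Lc a .
\]
Therefore
\begin{multline}\label{test}
\int_0^t\!\!\iint\Lc a\,\big(u+\chi F'(h)\big)=\delta\Big[\iint au\Big]_0^t\\
-\int_0^t\!\!\iint\big(\delta\,\pa_ta\;u+\delta\,a\psi F'(h)+\na\chi\cdot\na_va\;u\big).
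\end{multline}

\begin{lem}\label{corr}
Assume that the electrons with energy in $\mathcal J$ escape. Let $\kappa$ be smooth, with $0\le\kappa\le1$, $|h\kappa'(h)|\lesssim1$, and $\kappa(h)=0$ at the points where $h\notin\mathcal J$. Let $\Psi$ be as in Lemma \ref{flow}. Then for $\delta\le1$,
\begin{multline*}
\Big|\int_0^t\!\!\iint\kappa(h)\Psi\,\big(u+\chi F'(h)\big)\Big|\lesssim\sum_{t'\in\{0,t\}}\Big(\sqrt{\delta\Hc(t')}+\delta\Hc(t')\Big)\\
+\int_0^t\Big(\eps^{-1/4}\Hc+\sqrt{\delta\Hc}+\delta\eps\Big).
\end{multline*}
\end{lem}

\begin{proof}
We apply \eqref{test} to the smooth, compactly supported function
\[
a:=-\kappa(h)\,\vartheta(\delta h)\,\vartheta(\delta|x|)\int_0^\infty\vartheta(\delta s)\,\Psi(t,X(s))\,ds .
\]
We have $\Lc h=0$ and $\Lc[\Psi(t,X(s))]=\frac d{ds}\Psi(t,X(s))$. Integrating by parts in $s$ and using \eqref{flow1}, we get $\Lc a=\kappa(h)\Psi+r$ with
\[
|r|\lesssim p:=\delta\jp v\Gamma\,\one_{|x|\le2/\delta}+|\Psi|\,\big(\one_{|x|\ge1/\delta}+\one_{h\ge1/\delta}\big).
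\]
When $h\in\mathcal J$, \eqref{along} gives $|\psi|\lesssim h$ and $|v|\lesssim\sqrt h$, and we know that $b\lesssim\jp x$. So the derivatives of $\kappa(h)\vartheta(\delta h)$ are harmless, and \eqref{flow1} yields
\[
|a|+|\pa_ta|\lesssim\Gamma\,\one_{|x|\le2/\delta},\qquad|\na_va|\lesssim\frac{\jp x\,\Gamma}{b\sqrt h}.
\]

By \eqref{coer1}, any function $g$ satisfies
\[
\iint|gu|\lesssim\|ge^{-\gamma h}\|_{L^2}\sqrt\Hc+\|g\one_{h\ge H}\|_\infty\Hc .
\]
By \eqref{flow2}, the squared $L^2$ norm of $\delta\jp v\Gamma e^{-\gamma h}$ over $\{|x|\le2/\delta\}$ is $\lesssim\delta^2\int_{|x|\le2/\delta}\jp x^{-2}dx\lesssim\delta$. The other part of $pe^{-\gamma h}$ has $L^2$ norm $O(\delta^{\alpha-3/2})$. Hence
\[
\delta\iint\big(|a|+|\pa_ta|\big)|u|\lesssim\sqrt{\delta\Hc}+\delta\Hc,\qquad\iint|ru|\lesssim\sqrt{\delta\Hc}+\Hc .
\]
Next, $|F'(h)|\lesssim e^{-\gamma h}$, so \eqref{flow2} gives
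\[
\Big\|\int p\,|F'(h)|\,dv\Big\|_{L^{6/5}}\lesssim\delta\,\big\|\jp x^{-2}\big\|_{L^{6/5}(|x|\le2/\delta)}+\delta^{\alpha-5/2}\lesssim\sqrt\delta .
\]
Thus $\iint|r\chi F'(h)|\lesssim\sqrt{\delta\Hc}$. In the same way $\delta\iint|a\psi F'(h)|\lesssim\delta\eps$. Finally, by the first bound in \eqref{flow2},
\[
\iint|\na\chi||\na_va||u|\le\|\na_va\|_{L^\infty_xL^2_v}\|\na\chi\|_{L^2}\|u\|_{L^2}\lesssim\eps^{-1/4}\Hc .\qedhere
\]
\end{proof}

\medskip\noindent{\bf Conclusion.}
We apply Lemma \ref{corr} to $\Psi=\psi/(2\eps)$ and insert the result in \eqref{key}. For small $\delta$, Young's inequality allows us to absorb the terms at time $t$ in the left-hand side. We get
\begin{equation}\label{final}
\Hc(t)\lesssim\Hc(0)+\eps^2\delta+\int_0^t\Hc+\int_0^t\!\!\iint(1-\kappa(h))\,|\psi|\,\big|u+\chi F'(h)\big| .
\end{equation}

Under hypothesis (i) we take $\kappa=1$, by Lemma \ref{geom}(c), and the last term vanishes. Under hypothesis (ii) we take $\kappa=0$ for $h\le h_*$ and $\kappa=1$ for $h\ge(h_*+h_0)/2$. On the support of $1-\kappa$ we have $F'=0$ and, by Lemma \ref{coer}, $|u|\lesssim\eta_F$. So the last term is $O(\int_0^t\Hc)$. In both cases Gronwall's lemma proves Theorem \ref{main}.

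For Theorem \ref{small} we take $\kappa(h)=1-\vartheta(h/2\eps)$ and use Lemma \ref{geom}(a). On the support of $1-\kappa$ we have $|v|^2\le10\eps$. Therefore, for $\Psi$ as in Lemma \ref{flow},
\begin{equation}\label{low}
\iint(1-\kappa(h))|\Psi|\,\big|u+\chi F'(h)\big|\lesssim\eps^{3/4}\|u\|_{L^2}+\eps^{3/2}\|\chi\|_{L^6}\lesssim\eps^{3/4}\sqrt\Hc .
\end{equation}
The last term of \eqref{final} is thus $\lesssim\int_0^t\eps^{7/4}\sqrt\Hc\le\int_0^t(\eps^{7/2}+\Hc)$, and \eqref{small1} follows.

Under the additional assumptions, $\Hc\lesssim\eps^{7/2}$. For a test function $\Psi$, Lemma \ref{corr} and \eqref{low} then give
\[
\Big|\int_0^T\!\!\int\Psi\,\big(\rho_e-e^{\bp}(1+\chi)\big)\Big|\le C_\Psi\,\eps^{5/2}.
\]
Since $e^{\bp}(1+\chi)=1+\phi+\phi^2/2+O(\eps^3+\eps^2|\chi|+\chi^2)$ and $\|\chi\|_{L^6}\lesssim\eps^{7/4}$, we obtain \eqref{small2}. \qed

\section{From the two-species system to the Korteweg-de Vries equation}\label{sec3}

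\subsection{Preliminaries}

We now consider \eqref{VP} in one dimension, with $v\in\R$ and $x$ in the circle of length $\eps^{-1/2}$. The profile $F$ is flat-topped. We choose units so that $N(0)=N'(0)=1$, and set $\nu=N''(0)$. The energy is
\[
\Ec(t):=\frac12\iint v^2f_i+\iint\eta_F\big(f_e,\tfrac{v^2}2\big)+\frac12\int\phi_x^2 .
\]
Theorem \ref{weak} holds for bounded, non-negative, globally neutral data of finite energy, and weak solutions are defined as before. Here $\phi_x$ is bounded and belongs to $W^{1,1}$, so they are again renormalized.

Let $\Phi(\tau,y)$ be a smooth solution, on the unit circle $\T$, of the KdV equation
\begin{equation}\label{kdv}
2\Phi_\tau+(3-\nu)\Phi\Phi_y+\Phi_{yyy}=0 .
\end{equation}
Smooth data give global smooth solutions \cite{Bour}. We have $\Phi_\tau=\Xi_y$, with $\Xi:=-\frac{3-\nu}4\Phi^2-\frac12\Phi_{yy}$. Evaluating $\Phi$ and $\Xi$ at $\tau=\eps^{3/2}t$, $y=\sqrt\eps\,(x-t)$, we define
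\[
\bp:=\eps\Phi,\qquad U:=\eps\Phi+\eps^2\big(\Xi+\tfrac12\Phi^2\big),\qquad\bar\rho:=N(\bp)-\bp_{xx}.
\]
We keep the notation $h,\psi,\Lc,u,n,\chi$ of Section \ref{sec2}, and fix the additive constant in $\phi$ by $\int\chi=0$.

\subsection{Rigorous convergence result}

The relative entropy is now
\[
\Hc(t):=\frac12\iint f_i\,(v-U)^2+\iint\eta_F(f_e,h)+\frac12\int\chi_x^2 .
\]
It should be compared with the energy of the wave, which is of order $\eps^{3/2}$.

\begin{thm}\label{KdV}
For every $T>0$ there are $C,\eps_0>0$ such that, for $0<\delta\le\eps\le\eps_0$, every weak solution of \eqref{VP} with $\Hc(0)\le\eps^{3/2}$ satisfies
\[
\forall t\in[0,T\eps^{-3/2}],\qquad\frac{\Hc(t)}{\eps^{3/2}}\le C\Big(\frac{\Hc(0)}{\eps^{3/2}}+\eps+\frac{\delta^2}{\eps^2}\Big).
\]
\end{thm}

\begin{rque}
Assume $\delta=o(\eps)$ and $\Hc(0)=o(\eps^{3/2})$. In the variables $(\tau,y)$, uniformly for $\tau\le T$, $(\rho_e-1)/\eps$ converges to $\Phi$ in $L^1(\T)$, $(\rho_i-1)/\eps$ converges to $\Phi$ in the sense of distributions, and the rescaled ion velocities $v/\eps$ concentrate on $\Phi$. One may take $f_e=F(h)$ initially, and ions of density $\bar\rho$, mean velocity $U$ and temperature $o(\eps^2)$. This is the conclusion of \cite{HK13} in one dimension, with kinetic electrons in place of a prescribed law.
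\end{rque}

\subsection{Proof of Theorem \ref{KdV}}

We have $\bar\rho=1+\eps\Phi+\eps^2(\frac\nu2\Phi^2-\Phi_{yy})+O(\eps^3)$, and each derivative in $x$ or $t$ gains a factor $\sqrt\eps$. Consider
\[
R_1:=\bar\rho_t+(\bar\rho U)_x,\qquad R_2:=U_t+UU_x+\bp_x .
\]
The terms of order $\eps^{3/2}$ cancel. Those of order $\eps^{5/2}$ are the left-hand side of \eqref{kdv} and $\Phi_\tau-\Xi_y$ respectively. Hence $R_1,R_2=O(\eps^{7/2})$.

By \eqref{coer1}, for any interval $J$ of the circle,
\begin{equation}\label{L1}
\int_J\int|u|\,dv\,dx\lesssim\sqrt{|J|\Hc}+\Hc .
\end{equation}
The same holds for $f_e-F(v^2/2)$, with $\Ec$ in place of $\Hc$. With neutrality and \eqref{shift}, this gives $\Ec\lesssim\Hc+\eps^{3/2}$ and $\Hc\lesssim\Ec+\eps^{3/2}$. By the energy inequality, $\Hc(t)\lesssim\eps^{3/2}$, and the total mass of the ions is $O(\eps^{-1/2})$.

\medskip\noindent{\bf Study of the field.}
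We claim that
\begin{equation}\label{sup}
m:=\|\chi_x\|_\infty\lesssim\sqrt\eps .
\end{equation}
Since $\rho_i\ge0$, we have $\chi_{xx}=n+\bar\rho-\rho_i\le n+2$. By \eqref{L1},
\[
\chi_x(x')-\chi_x(x)\le C(x'-x)+C\Hc\qquad\text{for }x<x'.
\]
If $m\ge4C\Hc$, then $|\chi_x|\ge m/2$, with a constant sign, on an interval of length $m/(4C)$ on one side of a point where $|\chi_x|=m$. This interval is not the whole circle, as $\chi_x$ has zero mean. So $m^3\lesssim\Hc$. In all cases $m\lesssim\Hc^{1/3}+\Hc\lesssim\sqrt\eps$.

\medskip\noindent{\bf Study of the relative entropy.}
As in Section \ref{sec2},
\[
\Hc-\Ec=\iint f_i\big(\tfrac12U^2-vU\big)-\int\bp\,(\rho_i-1)+\int\big(\tfrac12\bp_x^2+Q(\bp)\big).
\]
By the equation for the ions, the derivative of this quantity is
\[
-\iint f_i(v-U)^2U_x+\iint f_i(U-v)R_2+\int\rho_iU\chi_x-\int\psi(\rho_i-\bar\rho).
\]
We substitute $\rho_i=\bar\rho+n-\chi_{xx}$ and $(\bar\rho U)_x=R_1-N'(\bp)\psi+\psi_{xx}$. The last two terms become
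\[
\frac12\int U_x\chi_x^2-\int\chi R_1+\iint U\chi_xu-\iint\psi\big(u+\chi F'(h)\big).
\]
We have $U_x=O(\eps^{3/2})$, and $\|\chi\|_{L^2}\lesssim\eps^{-1/2}\sqrt\Hc$ by Poincar\'e's inequality. So the terms containing $R_1$ and $R_2$ are $O(\eps^{11/4}\sqrt\Hc)$. We denote by $\mathcal O$ any quantity bounded by a constant times
\[
\eps^{3/2}\Hc+\big(\eps^{11/4}+\delta\eps^{5/4}\big)\sqrt\Hc .
\]
We have obtained
\begin{equation}\label{key1}
\Hc(t)\le\Hc(0)+\int_0^t\Big(\mathcal O+\iint U\chi_xu-\iint\psi\big(u+\chi F'(h)\big)\Big).
\end{equation}

\medskip\noindent{\bf Study of the linear term.}
Let $\kappa(h)$ be a smooth cutoff, equal to $0$ for $h\le h_0/4$ and to $1$ for $h\ge h_0/2$. For small $\eps$, $v$ is bounded away from $0$ on its support. We set
\[
a:=\kappa(h)\Big(\operatorname{sgn}(v)\sqrt{2h}-v+\frac{\eps^2\,\Xi}v\Big).
\]
This function is odd in $v$. It is $O(\eps/\jp v)$, as are its derivatives in $v$, and each derivative in $x$ or $t$ gains $\sqrt\eps$. Since $\Lc h=0$, $\Lc v=\bp_x$ and $\psi=-\bp_x+\eps^{5/2}\Xi_y$,
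\[
\Lc a=\kappa(h)\psi+O(\eps^{7/2}).
\]
Identity \eqref{test} extends to $a$ by truncation in $v$. In it, the term $a\psi F'(h)$ is odd in $v$ and disappears. The term $\delta\,\pa_ta\,u$ gives $\mathcal O$, because $\|\pa_ta\|_{L^2}\lesssim\eps^{5/4}$. The remainder $O(\eps^{7/2})$ gives $\mathcal O$, by \eqref{L1} and the bound on $\|\chi\|_{L^2}$. On the support of $1-\kappa$ we have $F'=0$ and $|u|\lesssim\eta_F$, and $\psi=O(\eps^{3/2})$. So this region gives $\mathcal O$ as well. Thus \eqref{key1} becomes
\begin{equation}\label{key2}
\Hc(t)\le\Hc(0)-\delta\Big[\iint au\Big]_0^t+\int_0^t\Big(\mathcal O+\iint p\,\chi_xu\Big),\qquad p:=U+\pa_va .
\end{equation}

\medskip\noindent{\bf Study of the quadratic term.}
The direct bound $\iint p\chi_xu=O(\eps\Hc)$ is too weak for times of order $\eps^{-3/2}$, so we use a second corrector. Let $\kappa_1(v)$ be a smooth cutoff that vanishes near $0$ and equals $1$ for $v^2\ge h_0/2$. On the support of $1-\kappa_1$ we have $|u|\lesssim\eta_F$. By \eqref{sup}, this region contributes $O(\eps^{3/2}\Hc)$.

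For the rest, set $q:=\kappa_1p/v$, so that
\[
|q|+|q_v|\lesssim\eps/\jp v,\qquad|q_x|+|q_t|\lesssim\eps^{3/2}/\jp v .
\]
By \eqref{form} and renormalization, $\eta:=\eta_F(f_e,h)$ satisfies
\[
(\delta\pa_t+v\pa_x+\phi_x\pa_v)\eta=u\,(v\chi_x-\delta\psi).
\]
Testing with $q$, which is allowed since $vq$ is bounded, we obtain
\[
\int_0^t\!\!\iint\kappa_1p\,\chi_xu=\delta\Big[\iint q\eta\Big]_0^t-\int_0^t\!\!\iint\Big((\delta q_t+vq_x+\phi_xq_v)\,\eta-\delta q\psi u\Big).
\]
By \eqref{sup}, the coefficient of $\eta$ in the last integral is $O(\eps^{3/2})$. Also $\|q\psi\|_{L^2}\lesssim\eps^{9/4}$. So the last term is $\int_0^t\mathcal O$.

\medskip\noindent{\bf Conclusion.}
The boundary terms are $O(\delta\eps^{3/4}\sqrt\Hc+\delta\eps\Hc)$, at times $0$ and $t$. By Young's inequality, for small $\eps$,
\[
\Hc(t)\lesssim\Hc(0)+\delta^2\eps^{3/2}+\eps^{3/2}\int_0^t\big(\Hc+\eps^{5/2}+\delta^2\eps^{-1/2}\big).
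\]
Gronwall's lemma on $[0,T\eps^{-3/2}]$ ends the proof. \qed

\section{Appendix A: Weak solutions of the two-species system}

We prove Theorem \ref{weak} by the method of Arsenev \cite{Ar}. Here $\delta$ is fixed. Let $m_j(\xi)=\vartheta(|\xi|/j)(1-\vartheta(j|\xi|))$. We replace the Poisson equation by
\[
\phi=m_j(D)(-\Delta)^{-1}(\rho_i-\rho_e),
\]
whose kernel is a Schwartz function, and the field energy by $\frac12\int\phi(\rho_i-\rho_e)$. As $0\le m_j\le1$, this new energy is at least $\frac12\int|\na\phi|^2$, and initially it is at most the original one.

We replace each datum by a convex combination of a mollification of it and of the background, with a compactly supported cutoff as coefficient. The upper bounds are preserved, because finite energy forces the supremum of the datum to be at least that of the background. By convexity of $\eta_P$, and by \eqref{mom} for the field, this can be done so that the energy is at most $\Ec(0)+1/j$.

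For this problem, Picard iteration gives a smooth solution whose difference with the background is rapidly decreasing. The energy is conserved: the two entropies vary at the rates $-\iint\na\phi\cdot v(f_i-\mu)$ and $\delta^{-1}\iint\na\phi\cdot vf_e$, and the field energy at the opposite of their sum. By \eqref{mom} it bounds all the derivatives of $\phi$ in $L^\infty$. The weighted estimates on the perturbation are then linear, so the solution is global.

Let $j\to\infty$. The distribution functions are bounded and weakly equicontinuous in time. A subsequence therefore converges weakly-$*$ for every $t$, and by \eqref{mom} the densities converge in the sense of distributions. The $m_j$ are uniformly bounded Mikhlin multipliers, so $\na\phi$ is bounded in $L^2$ and $\na^2\phi$ in $L^2+L^{5/3}$. Hence $\na\phi(t)$ converges strongly in $L^2_{loc}$ for every $t$, and we can pass to the limit in the equations. The energy inequality follows from convexity and lower semicontinuity. On the circle the proof is the same, with $v^2f_i/2$ in place of $\eta_G$. \qed

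\section{Appendix B: Regular solutions of the system for ions}

We prove Theorem \ref{regular}. Let $\rho$ be bounded, with $\inf\rho>0$. Constant sub- and supersolutions give a bounded solution of $-\Delta\phi+N(\phi)=\rho$, which is unique since $N'>0$. Write $N(\phi)-1=q\phi$, with $0<c\le q\le C$. The maximum principle gives $|\phi|\le(c-\Delta)^{-1}|\rho-1|$. The kernel of $(c-\Delta)^{-1}$ and its gradient are integrable and exponentially decreasing, so they preserve polynomial weights.

We next differentiate the equation $k$ times. Then $(N'(\phi)-\Delta)\na^k\phi$ equals $\na^k\rho$ plus products of lower derivatives of $\phi$, which are $O(\jp x^{-2\alpha-k})$. By induction,
\[
\|\phi\|_k+\|\na\phi\|_k\le C_k\|\rho-1\|_k,
\]
where $C_k$ depends on $\inf\rho$, $\sup\rho$ and on the norms of $\rho-1$ of lower order. The same argument shows that $\rho\mapsto\na\phi$ is locally Lipschitz for $\|\cdot\|_0$.

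The perturbation $g=\bar f-\mu$ solves
\[
\pa_tg+v\cdot\na_xg-\na\bp\cdot\na_vg=\na\bp\cdot\na\mu .
\]
Let $|g|_k=\sum_{j+l\le k}\sup\jp x^{\alpha+j}|\na_x^j\na_v^lg|$. In finite time the characteristics that meet the support of $g$ move by a bounded amount, so the weights along them are comparable. Differentiating the equation, we find
\[
|g(t)|_k\le C|g(0)|_k+C\int_0^t|g|_k .
\]
The constant depends on the velocity support, on $\inf\bar\rho$ and on $|g|_{\max(1,k-1)}$. Moreover $|\pa_t\bar\rho|\lesssim|g|_1$.

On a short interval, the Picard iterates therefore keep a positive density, are bounded for $|\cdot|_1$, and contract for $|\cdot|_0$. The estimates for $k\ge2$ are linear in the highest norm, so they hold on the same interval. Time derivatives are obtained from the equations. For data of size $O(\eps)$, the same inequality and a continuation argument give bounds $O(\eps)$ on any fixed interval. \qed

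\end{document}
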